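\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\YY}{\mathcal Y}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exc}{Exc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{Polynomial termination of the K\"ahler MMP with scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the length of the minimal model program with scaling for every strongly $\Q$-factorial compact K\"ahler klt pair. The scaling class may be any nef class which is big on the general Iitaka fibre, and the bound is polynomial in the reciprocal of its normalized volume on that fibre. For polarized log smooth pairs, we also show that the number of distinct scaling numbers above $1/T$ is bounded by a polynomial in $T$ which depends only on the dimension and on the coefficients of the boundary.
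\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The minimal model program for compact K\"ahler klt pairs can be run thanks to Hacon and Xie \cite{HX26}, who also proved termination with scaling when the boundary is big or the pair is not pseudo-effective. Hacon and Wang \cite[Theorem 1.1]{HW26} then showed that every MMP with scaling of a K\"ahler class terminates for klt pairs with rational boundary. Hu and Liu \cite[Theorem 1.3]{HL26} obtained this for dlt pairs with real boundary. Both proofs are by contradiction and give no estimate for the number of steps. Here we prove an estimate which is polynomial as the scaling class degenerates, and which also applies to many nef classes that are not big.

\begin{theorem}\label{t-main}
Let $(X,B)$ be a strongly $\Q$-factorial compact K\"ahler klt pair of dimension $n$, where $B$ is an effective $\R$-divisor, and fix a norm on $H^{1,1}_{\rm BC}(X,\R)$. Let $F$ be a general fibre of the Iitaka fibration of $K_X+B$ if $K_X+B$ is pseudo-effective, and let $F=X$ otherwise. Put $k=\dim F$. There are constants $C$ and $N$ with the following property. If $\omega\ne0$ is a nef class with $\int_F\omega^k>0$, then every $K_X+B$ minimal model program with scaling of $\omega$ terminates after at most
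\[ C\left(\frac{\|\omega\|^k}{\int_F\omega^k}\right)^{N} \]
steps. One can take $N=(2n+1)b^2$, where $b$ is the second Betti number of a projective log resolution of $(X,B)$.
\end{theorem}

For integral classes, the scaling numbers are controlled by constants which involve neither the degree nor the topology of $X$. The next result extends Kawamata's rationality theorem from the first step of the program to all of its steps.

\begin{theorem}\label{t-rat}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $(X,B)$ be a klt pair such that $dB$ is an integral divisor with simple normal crossing support, where $d\in\Z_{>0}$. Let $\omega$ be a K\"ahler class such that either
\begin{enumerate}
\item[(a)] $\omega=c_1(H)$ for an ample line bundle $H$, or
\item[(b)] $\omega$ is the $(1,1)$-part of an integral class, and $\omega\cdot\Gamma\geq\mult_x\Gamma$ for every curve $\Gamma\subset X$ and every $x\in X$.
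\end{enumerate}
If $1/t$ is the scaling number of a flip or divisorial contraction in a $K_X+B$ minimal model program with scaling of $\omega$, then $t$ is a rational number with denominator at most $C(1+t)^{2n}$. For $T\geq1$, at most $CT^{4n+1}$ distinct scaling numbers are $\geq1/T$. Here $C$ depends only on $n$ and $d$.
\end{theorem}

Some dependence on $T$ is necessary. If we blow up $T$ points of a projective manifold with nef canonical class, then a suitable ample line bundle has scaling numbers $1,1/2,\ldots,1/T$.

We deduce Theorem \ref{t-main} from a statement on generalized pairs in which the program need not be with scaling.

\begin{theorem}\label{t-slope}
Let $(X,B+\bbeta)$ be a strongly $\Q$-factorial compact K\"ahler generalized klt pair of dimension $n$, $\eta$ a K\"ahler class, and $b$ the second Betti number of a projective log resolution. There is a constant $C$ with the following property. Let $T\geq1$, and let $\xi\in H^{1,1}_{\rm BC}(X,\R)$ be such that $\xi-\eta$ and $T\eta-\xi$ are pseudo-effective. Then any $K_X+B+\bbeta_X$ minimal model program whose steps are all non-positive for $T(K_X+B+\bbeta_X)+\xi$ has at most $CT^{(2n+1)b^2}$ steps.
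\end{theorem}

We do not claim that the exponents are optimal. In fact we expect the following statement, which we have not been able to prove. Termination of arbitrary sequences of flips is not proved here either.

\begin{conjecture}
For $(X,B)$ as in Theorem \ref{t-main}, the length of a minimal model program with scaling of a nef class $\omega$ is bounded independently of $\omega$.
\end{conjecture}

The closest earlier estimates concern projective pairs of general type or with big boundary. For these, Han, Qi and Zhuang \cite{HQZ25} bounded local volumes and Cartier indices along the MMP, and Hashizume \cite{Has26} proved effective termination in all dimensions, following \cite{HLZ25} in low dimensions. We take from \cite{HQZ25} the idea of bounding local volumes by comparing the transform of a big class with the log discrepancies. Finiteness statements like Theorem \ref{t-rat} are known for the pseudo-effective threshold, see \cite{DiC17}, \cite{HaL20}.

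\subsection{Sketch of the proof}\label{ss-sketch}
We begin with some notation. We may assume that $n\geq2$. Let
\[X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_l\]
be finitely many flips and divisorial contractions for $D=K_X+B+\bbeta_X$, where $\bbeta=0$ except in Theorem \ref{t-slope}. Our bounds will not depend on $l$, so they imply termination. Each $X_i$ is compact K\"ahler and strongly $\Q$-factorial, and the step starting from $X_i$ is given by the contraction $f_i:X_i\to Z_i$ of a $D_i$-negative extremal ray $R_i$. A subscript $i$ on a class denotes its transform on $X_i$. The program is with scaling of $\omega$ if there are numbers $\lambda_0\geq\lambda_1\geq\cdots>0$ such that $D_i+\lambda_i\omega_i$ is nef and trivial on $R_i$.

Fix a projective log resolution $p:W\to X$. Let $r:Y\to W$ and $q_i:Y\to X_i$ be a common projective log resolution, which we replace by a higher one whenever convenient. We write $A_i(E)$ for the log discrepancy of a prime divisor $E$ with respect to the pair on $X_i$, and $A_{X_i}(E)$, $A_W(E)$ for the log discrepancies without boundary. Define divisors $\Delta_i$ and $N_i$ on $Y$ by
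\[\ord_E\Delta_i=A_{i+1}(E)-A_i(E),\qquad N_i=\sum_{j<i}\Delta_j .\]
Then $q_0^*D=q_i^*D_i+[N_i]$. By the negativity lemma, $\Delta_i$ is effective and $q_{i+1}$-exceptional, and $\ord_E\Delta_i>0$ whenever the centre of $E$ on $Z_i$ lies in $f_i(\Exc f_i)$. Since the initial pair is klt, there is an $\epsilon>0$, depending only on this pair and on $W$, such that for every $E$
\begin{equation}\label{e-disc}
\epsilon A_W(E)\leq A_0(E)\leq A_i(E)\leq A_{X_i}(E),\qquad \ord_EN_i\leq A_i(E).
\end{equation}
For a class $\xi$ on $X$, define $t_j$ by $(\xi_j+t_jD_j)\cdot R_j=0$. The class $\xi_j+t_jD_j$ descends to $Z_j$ (cf.\ \cite[Section 3]{HW26}), and therefore
\begin{equation}\label{e-G}
q_i^*\xi_i=q_0^*\xi+[G_i(\xi)],\qquad G_i(\xi):=\sum_{j<i}t_j\Delta_j .
\end{equation}
If all $t_j\leq T$, where $T\geq0$, then $\ord_EG_i(\xi)\leq TA_i(E)$.

If $\xi$ is big, then $-G_i(\xi)$ carries a definite amount of positivity over $X_i$. In Section \ref{s-mather} we use this positivity to extend first order jets along an arc, and we deduce that the Mather log discrepancies of $X_i$ are at most $O(T)$ times the usual ones. This argument is local on $X_i$ and uses only degrees of curves, which is why the constants in Theorem \ref{t-rat} do not depend on $X$. In Sections \ref{s-approx} and \ref{s-index} we pass to an algebraic germ and convert this estimate into a bound $O(T^n)$ for local Cartier indices.

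Given $i<j$, we then pick a divisor $E$ of bounded log discrepancy with $A_i(E)<A_j(E)$. Comparing the orders along $E$ of the transforms of a class on $X_i$ and on $X_j$ gives an integral linear form on $H^2(W,\R)$, of height $O(T^{2n+1})$, which separates the two K\"ahler cones. Thus the number of models is at most the number of cells of a fixed hyperplane arrangement, and Theorem \ref{t-slope} follows. For $j=i+1$, the same linear form computes the scaling number, which gives Theorem \ref{t-rat}. For Theorem \ref{t-main} we also need a lower bound for $\lambda_i\|\omega\|$ which is uniform on the whole nef cone. It is proved in Section \ref{s-gap}, using one good minimal model of $(X,B)$.

\vskip.3cm
\noindent{\bf AI statement.}
This paper was written by an AI system. Two results that we cite, namely \cite[Proposition 4.3]{HW26} and the existence of good minimal models, rest on preprints of OpenAI, as explained in \cite{HW26} and \cite{HL26}.

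\section{Mather discrepancy bounds}\label{s-mather}
Let $V$ be a normal complex space of dimension $n$, and $E$ a prime divisor on a resolution $q:Y\to V$. The Mather log discrepancy of $E$ is
\[\widehat A_V(E)=1+\min\ord_E q^*(dg_1\wedge\cdots\wedge dg_n),\]
where the $g_j$ range over holomorphic germs at the image of a general point of $E$. We say that $V$ is klt if $(V,0)$ is klt. Kawamata--Viehweg vanishing will always refer to its relative version for projective bimeromorphic morphisms of complex spaces, see \cite{Nak87}, \cite{Fuj22}.

\begin{proposition}\label{p-mather}
Let $V$ be a compact klt space and $W$ a compact manifold, both of dimension $n\geq2$. Let $q:Y\to V$ and $r:Y\to W$ be projective resolutions such that every $r$-exceptional divisor is $q$-exceptional. Let $G$ be an $\R$-divisor on $Y$ such that
\begin{equation}\label{e-sesh}
q_*G\geq0\qquad\text{and}\qquad -G\cdot\Gamma\geq\mult_w(r_*\Gamma)
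\end{equation}
for every $q$-contracted curve $\Gamma$ and every $w\in W$. Then every prime divisor $E$ over $V$ satisfies
\[\widehat A_V(E)\leq(2n+1)A_W(E)+n(n+1)\ord_EG.\]
\end{proposition}
\begin{proof}
The hypotheses persist when $G$ is pulled back to a higher model. So we may assume that there is a simple normal crossing divisor $\Sigma\subset Y$ containing $E$, the support of $G$, $\Exc(q)$ and $\Exc(r)$. Let $\DD$ be a small disc with coordinate $t$. Choose an arc $\gamma:\DD\to Y$ which meets $\Sigma$ only for $t=0$, transversally and at a general point of $E$.

\smallskip\noindent{\bf Step 1.}
Let $\widetilde W\to W\times\DD$ be the blow up of the graph of $r\gamma$, with exceptional divisor $H_0\cong\mathbb P^{n-1}\times\DD$. After shrinking $\DD$, choose a projective resolution $\YY\to Y\times\DD$ which dominates $\widetilde W$ and which over $t\neq0$ is the blow up of the graph of $\gamma$. Let $\overline H$ and $H$ be the total and the strict transform of $H_0$ on $\YY$. We may assume that $\overline H$, the preimage of $\Sigma$ and the fibre over $t=0$ together have simple normal crossing support. Let $\pi:\YY\to V\times\DD$ be the induced morphism. Divisors on $Y$ and their pullbacks to $\YY$ are denoted by the same letter.

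We claim that $-(\overline H+G)$ is $\pi$-nef. A $\pi$-contracted curve lies over a single $t_0\in\DD$, and the fibre of $\widetilde W$ over $t_0$ is the blow up of $W$ at $w=r\gamma(t_0)$. So the degree of $\overline H$ on this curve is at most the multiplicity at $w$ of its pushforward to $W$. The claim now follows from \eqref{e-sesh}. Put
\[L=H+\left\lceil K_{\YY/V\times\DD}-(n+1)(\overline H+G)\right\rceil .\]
Kawamata--Viehweg vanishing gives $R^1\pi_*\OO_\YY(L-H)=0$, and so
\begin{equation}\label{e-surj}
\pi_*\OO_\YY(L)\longrightarrow\pi_*\OO_H(L)\quad\text{is surjective.}
\end{equation}
A prime divisor on $\YY$ which is not $\pi$-exceptional is not exceptional over $W\times\DD$, and hence is not a component of $\overline H$. As $q_*G\geq0$, its coefficient in $L$ is $\leq0$. Therefore $\pi_*\OO_\YY(L)\subset\OO_{V\times\DD}$.

\smallskip\noindent{\bf Step 2.}
Let $\Xi=K_{Y/V}-K_{Y/W}$. Since $K_{\YY/V\times\DD}=K_{\YY/\widetilde W}+(n-1)\overline H+\Xi$, we have
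\[L+\overline H=(K_{\YY/\widetilde W}+H-\overline H)+\lceil\Xi-(n+1)G\rceil .\]
Neither summand contains $H$, and neither meets $H$ over $t\neq0$. By adjunction, the first one restricts to $K_{H/H_0}\geq0$. The map $H\to Y$ factors through $\gamma$, so the restriction of the second one is at least $-e\operatorname{div}(t)$, where
\[e=\lceil(n+1)\ord_EG+A_W(E)-A_V(E)\rceil\leq(n+1)\ord_EG+2A_W(E).\]
Let $z_1,\ldots,z_n$ be coordinates on $W$ at $r\gamma(0)$. The functions $z_j-z_j(r\gamma(t))$ define sections $\zeta_j$ of $\OO_{H_0}(-H_0)$. By the above, $t^e\zeta_j$ pulls back to a section of $\OO_H(L)$.

\smallskip\noindent{\bf Step 3.}
By \eqref{e-surj}, this section lifts to a holomorphic function $g_j$ on $V\times\DD$ near $(q\gamma(0),0)$. Over $t\neq0$ we have $L=-H$ near $H$, and both $q$ and $r$ are isomorphisms near $\gamma(t)$. So the differential of $g_j(\,\cdot\,,t)$ at $q\gamma(t)$ is $t^edz_j$. Writing $d_V$ for the differential along $V$, we get
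\[q^*(d_Vg_1\wedge\cdots\wedge d_Vg_n)=t^{ne}\,r^*(dz_1\wedge\cdots\wedge dz_n)\]
as sections of the line bundle $\gamma^*\OO_Y(K_Y)$. The right hand side vanishes at $t=0$ to order $ne+A_W(E)-1$. The left hand side is an $\OO_\DD$-linear combination of pullbacks of wedge products of differentials of functions on $V$, so it vanishes to order at least $\widehat A_V(E)-1$. Hence $\widehat A_V(E)\leq A_W(E)+ne$.
\end{proof}

\section{Algebraic approximation}\label{s-approx}
The results on local volumes that we need are stated for algebraic germs. We reduce to that case by a variant of \cite[Proposition 4.2]{HW26}. As there, the main tool is Popescu's theorem.

\begin{lemma}\label{l-approx}
Let $(V,x)$ be a klt analytic germ, $\pi:(V,x)\to(\C^n,0)$ a finite surjective map, and $q:Y\to V$ a projective resolution, viewed as a germ along $Y_0=q^{-1}(x)$. Let $\sum E_j$ be a simple normal crossing divisor on this germ, with each $E_j\cap Y_0$ nonempty and connected, such that the ramification divisor of $g=\pi q$ has the form $\sum k_jE_j$. Let $\LL_1,\ldots,\LL_s$ be line bundles on $Y$.

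Then there are morphisms of algebraic varieties $Y'\xrightarrow{q'}V'\to S$, points $x'\in V'$ and $o\in S$, a simple normal crossing divisor $\sum E_j'$ and line bundles $\LL'_1,\ldots,\LL'_s$ on $Y'$, such that:
\begin{enumerate}
\item $S$ is smooth of dimension $n$, $V'$ is normal and finite over $S$, $x'$ is the only point over $o$, and $q'$ is a projective resolution;
\item $q'^{-1}(x')$ is identified with $Y_0$, compatibly with the divisors and the line bundles;
\item the ramification divisor of $Y'\to S$ is $\sum k_jE'_j$;
\item $E'_j$ is $q'$-exceptional if and only if $E_j$ is $q$-exceptional;
\item $K_{V'}$ is $\Q$-Cartier and $A_{V'}(E'_j)=A_V(E_j)$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
The divisor $R=q_*\sum k_jE_j$ is a canonical divisor on $V$. Write $q^*R=\sum c_jE_j$, and choose $u\in\Z_{>0}$ such that $uR$ is principal.

\smallskip\noindent{\bf Step 1.}
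By relative GAGA, $Y$ is defined by a closed subscheme of $\mathbb P^M$ over $\C\{z_1,\ldots,z_n\}$, and the divisors and line bundles are algebraic. As $Y$ is smooth of dimension $n$, this subscheme is locally cut out by $M$ equations. By \cite[Tag 07GC]{Stacks}, $\C\{z\}$ is a filtered colimit of smooth $\C[z]$-algebras. So the following finitely presented data descend to a scheme $U$ which is smooth over $\mathbb A^n$: the subscheme $Y_U\subset\mathbb P^M_U$ with its local systems of $M$ equations, the line bundles $\OO(E_j)$ with their sections, the $\LL_k$, a trivialization of $\OO(u\sum c_jE_j)$, and the equality between the zeroth Fitting ideal of the relative differentials and $\prod I_{E_j}^{k_j}$. Let $E_{U,j}\subset Y_U$ be the zero schemes of the sections. The original data are recovered by restricting to the image $S_0$ of a holomorphic section $(\C^n,0)\to(U,o)$.

Choose a smooth algebraic subvariety $S\subset U$ through $o$ with $T_oS=T_oS_0$, and let $Y'$, $E'_j$, $\LL'_k$ be the restrictions to $S$. The fibre over $o$ is unchanged. At each of its points, $\mathbb P^M\times S$ and $\mathbb P^M\times S_0$ have the same tangent space. So the $M$ equations of $Y_U$, together with the equations of those $E_{U,j}$ which contain the point, have independent differentials on $\mathbb P^M\times S$. After shrinking $S$, it follows that $Y'$ and the $E'_j$ are smooth and irreducible and that $\sum E_j'$ has simple normal crossings. Fitting ideals commute with base change, so $Y'\to S$ is generically finite and (3) holds. Let $V'$ be its Stein factorization. Then (1) and (2) hold.

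\smallskip\noindent{\bf Step 2.}
For the same reason $E_{U,j}$ is smooth of dimension $n-1+c$ along $Y_0$, where $c=\dim U-n$. Let $T_j$ be its image in $(U,o)$. The image of $E_j$ is $T_j\cap S_0$, which has dimension at least $\dim T_j-c$. On the other hand, all fibres of $E_{U,j}\to T_j$ have dimension at least $n-1+c-\dim T_j$. So the image of $E_j$ has dimension exactly $\dim T_j-c$. The same argument applies to $E'_j$, and this proves (4).

Finally, $u\sum c_jE'_j$ is principal, and by (4) we have $c_j=k_j$ whenever $E'_j$ is not $q'$-exceptional. So $q'_*\sum k_jE'_j$, which is a canonical divisor near $x'$, is $\Q$-Cartier with pullback $\sum c_jE'_j$. Both log discrepancies in (5) are therefore equal to $1+k_j-c_j$.
\end{proof}

\section{Cartier index bounds}\label{s-index}
We first record a consequence of a result of Hacon and Wang.

\begin{lemma}\label{l-mld}
There is a constant $a_n$ such that, for every compact klt space $V$ of dimension $n\geq2$ and every $x\in V$, some prime divisor $E$ over $V$ has centre $x$ and $A_V(E)\leq a_n$.
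\end{lemma}
\begin{proof}
Taking the automorphisms to be trivial in \cite[Proposition 4.3]{HW26} gives the following. Any sequence of $n$-dimensional Gorenstein klt analytic germs has a subsequence which carries integer-valued divisorial valuations, centred at the closed points, with bounded log discrepancies. Suppose that the lemma fails, and apply this to the index one covers of a sequence of counterexamples. The restriction of such a valuation to $(V,x)$ is integer valued and has the same log discrepancy. By \cite[Subsection 5.2]{HW26} it is a positive integral multiple of $\ord_E$ for a prime divisor $E$ over $V$. This is a contradiction.
\end{proof}

The next proposition states the index bound in the form in which we use it. One should think of $\ell(\alpha)$ as the coefficient of $E$ in $q^*q_*\alpha-\alpha$.

\begin{proposition}\label{p-index}
Let $V,W,Y,G$ be as in Proposition \ref{p-mather}. Suppose that for some $\tau\geq1$, every prime divisor $P$ over $V$ satisfies
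\begin{equation}\label{e-tame}
A_W(P)\leq\tau A_V(P)\qquad\text{and}\qquad\ord_PG\leq\tau A_V(P).
\end{equation}
Let $\Sigma\subset Y$ be a simple normal crossing divisor containing $\Exc(q)$, and let $E$ be a component of $\Sigma$. Then there are a linear map $\ell:H^2(Y,\R)\to\R$ and a positive integer $m\leq((n+1)(n+2)\tau)^n$ such that:
\begin{enumerate}
\item $m\ell$ takes integer values on integral classes;
\item if $\Xi$ is an $\R$-divisor supported on $\Sigma$ with $q_*\Xi\leq0$, and $\alpha+[\Xi]$ has non-negative degree on all $q$-contracted curves, then $\ell(\alpha)\geq\ord_E\Xi$.
\end{enumerate}
In particular $\ell(\alpha)=\ord_E\Xi$ if $\Xi$ is $q$-exceptional and $\alpha+[\Xi]$ vanishes on all $q$-contracted curves.
\end{proposition}
\begin{proof}
Let $\tau'=(n+1)(n+2)\tau$. By Proposition \ref{p-mather} we have $\widehat A_V\leq(\tau'-1)A_V$. We may replace $Y$ by a higher model. So we may assume that it dominates the Nash blow up, that is, $\mathcal Q=q^*\Omega_V/\text{torsion}$ is locally free. Fix $x\in q(E)$ and an embedding $(V,x)\subset(\C^M,0)$. From now on we work near $Y_0=q^{-1}(x)$.

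\smallskip\noindent{\bf Step 1.}
A general linear map $\pi\in\Lambda:=\operatorname{Hom}(\C^M,\C^n)$ is finite on $(V,x)$. The ramification divisor of $\pi q$ is
\[\Pi_\pi+\sum_{P\subset\Sigma}(\widehat A_V(P)-1)P,\]
where $\Pi_\pi$ is the degeneracy divisor of $d\pi:\OO_Y^{\oplus n}\to\mathcal Q$. The differentials of the linear forms generate $\mathcal Q$. So on $Y\times\Lambda$, the pair formed by $\Sigma\times\Lambda$ and the universal degeneracy divisor is locally the product of $(Y,\Sigma)$, a vector space, and the log canonical pair $({\rm Mat}_{n\times n},\{\det=0\})$. By Sard's theorem applied to a log resolution of this pair, $(Y,\Sigma+\Pi_\pi)$ is log canonical for almost every $\pi$. Fix such a $\pi$.

Let $v=\ord_Q$ for a prime divisor $Q$ over the germ, and let $k_Q$ be the order of the Jacobian of $\pi$ along $Q$. Since $v(\Pi_\pi)\leq A_{Y,\Sigma}(v)$, we obtain
\begin{equation}\label{e-proj}
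1+k_Q\leq2A_{Y,\Sigma}(v)+\sum_{P\subset\Sigma}\widehat A_V(P)v(P)
\leq\tau'\Bigl(A_{Y,\Sigma}(v)+\sum_{P\subset\Sigma}A_V(P)v(P)\Bigr)=\tau'A_V(Q).
\end{equation}

\smallskip\noindent{\bf Step 2.}
Let $\alpha_1,\ldots,\alpha_s\in H^2(Y,\Z)$ be a basis modulo torsion. Since $R^2q_*\OO_Y=0$, each $\alpha_k$ is the first Chern class of a line bundle $\LL_k$ near $Y_0$. We pull everything back to a projective log resolution of the germ of $(Y,\Sigma+\Pi_\pi)$, and apply Lemma \ref{l-approx}. Let $E'\subset Y'$ correspond to a component of the strict transform of $E$.

By \eqref{e-proj} and by (3) and (5) of the lemma, we have $1+k_j\leq\tau'A_{V'}(E'_j)$ for all $j$. As $\sum E'_j$ has simple normal crossings, it follows that $V'$ is klt and that
\[A_S(v|_S)\leq\tau'A_{V'}(v)\]
for every divisorial valuation $v$ over $V'$. Here $v|_S$ is the restriction of $v$ to $\C(S)$.

Let $V''\to V'$ be a small $\Q$-factorialization \cite[Corollary 1.4.3]{BCHM10}, and let $x''$ be a closed point over $x'$ in the centre of $E'$. If $v$ is centred at $x''$, then the inclusion $\OO_{S,o}\subset\OO_{V'',x''}$ induces injections modulo the valuation ideals. So $\vol(v)\geq\vol(v|_S)$. On the smooth variety $S$ we have $A_S(v|_S)^n\vol(v|_S)\geq n^n$ by \cite{dFEM04}. (A similar comparison of volumes with Mather discrepancies appears in \cite{dFM15}.) The normalized volume is an infimum over divisorial valuations \cite{LX20}, and hence
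\[\widehat{\vol}(x'',V'')=\inf_vA_{V''}(v)^n\vol(v)\geq(n/\tau')^n.\]
Under the index one cover of a Weil divisor, the normalized volume is multiplied by the degree \cite[Theorem 1.3]{XZ21}, and it never exceeds $n^n$ \cite{LX19}. So every Weil divisor on $V''$ has Cartier index at most $\tau'^n$ at $x''$.

\smallskip\noindent{\bf Step 3.}
Write $\LL'_k=\OO_{Y'}(L_k)$, and let $L''_k$ be the pushforward of $L_k$ to $V''$. The $L''_k$ generate a finite subgroup of the class group of $\OO_{V'',x''}$. Its exponent $m$ is the order of one of its elements, so $m\leq\tau'^n$. We set
\[\ell(\alpha_k)=\ord_{E'}L''_k-\ord_{E'}L_k\]
and extend by linearity. Then (1) holds.

Let $\alpha=\sum b_k\alpha_k$ and $\Xi$ be as in (2). Put $L=\sum b_kL_k$, let $\Xi'$ be the divisor on $Y'$ corresponding to $\Xi$, and let $L''$, $\Xi''$ be their pushforwards to $V''$. By (2) and (4) of Lemma \ref{l-approx}, $L+\Xi'$ is nef on $q'^{-1}(x')$ and $\Xi''\leq0$. Since ampleness is open, $L+\Xi'$ is nef over $\operatorname{Spec}\OO_{V',x'}$. The negativity lemma, on a common resolution of $Y'$ and $V''$, now gives
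\[\ord_{E'}(L+\Xi')\leq\ord_{E'}(L''+\Xi'')\leq\ord_{E'}L''.\]
This is (2). The last assertion follows by applying (2) to $\pm\alpha$ and $\pm\Xi$.
\end{proof}

\section{A lower bound for the scaling numbers}\label{s-gap}
For one K\"ahler class, a lower bound for the scaling numbers follows from \cite{HW26} or \cite[Lemma 4.1]{HL26}. We need a bound which holds for all nef classes at once.

\begin{proposition}\label{p-gap}
Let $(X,B)$ be as in Theorem \ref{t-main}. There is a $\delta>0$ such that, for every nef class $\omega$ with $\|\omega\|=1$, all steps of any $K_X+B$ minimal model program with scaling of $\omega$ have $\lambda_i\geq\delta$.
\end{proposition}
\begin{proof}
Fix a K\"ahler class $\eta$ such that $\eta-\omega$ is K\"ahler whenever $\|\omega\|=1$. Consider the step starting from $X_i$, and write $\lambda=\lambda_i$ and $q=q_i$. In \eqref{e-G} for the class $\omega$ we have $t_j=1/\lambda_j$. So $G_i:=G_i(\omega)$ satisfies $0\leq\lambda G_i\leq N_i$, and
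\[q_0^*(D+\lambda\omega)=q^*(D_i+\lambda\omega_i)+[N_i-\lambda G_i].\]
In particular $D+\lambda\eta$ is pseudo-effective. This proves the proposition if $D$ is not pseudo-effective.

Suppose that $D$ is pseudo-effective. By \cite[Theorem 1.3]{HL26} (see also \cite[Theorem 1.1 and Corollary 1.2]{HW26} for rational $B$), some finite $D$-MMP ends with a model $X_{\min}$ on which $D_{\min}$ is semiample. We fix this program, assume that $Y$ dominates $X_{\min}$, and write
\[P=q_{\min}^*D_{\min},\qquad q_0^*D=P+[N_{\min}],\qquad q_{\min}^*\eta_{\min}=q_0^*\eta+[G_{\min}].\]
We also fix an expression $P=\sum c_kM_k$, where $c_k>0$ and the $M_k$ are pullbacks of globally generated line bundles on $X_{\min}$. Since $(X,B)$ is klt, there is a constant $c>0$ with $\ord_EG_{\min}\leq cA_0(E)$ for all $E$. None of these data depend on $\omega$. We will show that $D_i$ is nef if $\lambda$ is sufficiently small in terms of them, which contradicts the existence of $R_i$.

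\smallskip\noindent{\bf Step 1.}
Let $\Phi=N_{\min}-N_i$, so that $[\Phi]=q^*D_i-P$. Then $-\Phi$ is $q$-nef and $q_*\Phi\geq0$, so $\Phi\geq0$. A divisor of $X$ which is contracted on $X_i$ appears in $N_i$, hence in $N_{\min}$. So every $q$-exceptional divisor is $q_{\min}$-exceptional. The left hand side of
\[q^*(D_i+\lambda\omega_i)+\lambda q_0^*(\eta-\omega)=q_{\min}^*(D_{\min}+\lambda\eta_{\min})+[\Phi+\lambda G_i-\lambda G_{\min}]\]
is nef, and the divisor on the right is $q_{\min}$-exceptional. By the negativity lemma this divisor is $\leq0$. Thus $\Phi\leq\lambda G_{\min}$, and \eqref{e-disc} gives
\begin{equation}\label{e-Phi}
0\leq\ord_E\Phi\leq c\lambda A_{X_i}(E)\qquad\text{for all }E.
\end{equation}
If $E$ is a divisor on $X_i$, then $\ord_E\Phi$ is a coefficient of the fixed divisor $q_{0*}N_{\min}$, and it is at most $c\lambda$. So $\Phi$ is $q$-exceptional when $\lambda$ is small.

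\smallskip\noindent{\bf Step 2.}
As $X_i$ is strongly $\Q$-factorial, there are $q$-exceptional $\Q$-divisors $\Phi_k$ such that $M_k+\Phi_k$ is numerically trivial over $X_i$. By the negativity lemma, $\Phi_k\geq0$ and $\Phi=\sum c_k\Phi_k$. Suppose that $(n+1)c\lambda<c_k$ for all $k$. We show that $\Phi_k=0$ by the Koszul argument from the proof of Skoda's theorem.

By \eqref{e-Phi}, the divisor $\lceil K_{Y/X_i}-(n+1)\Phi_k\rceil$ is effective and $q$-exceptional. So the associated line bundle $\mathcal F$ satisfies $q_*\mathcal F=\OO_{X_i}$. By Kawamata--Viehweg vanishing, $\mathcal F\otimes M_k^{-j}$ has no higher direct images for $0\leq j\leq n+1$. Choose sections $s_0,\ldots,s_n$ of $M_k$ without common zeros. Their Koszul complex shows that
\[(s_0,\ldots,s_n):q_*(\mathcal F\otimes M_k^{-1})^{\oplus(n+1)}\longrightarrow\OO_{X_i}\]
is surjective. So over a neighbourhood of any point of $X_i$, the zero divisor of some $s_j$ is $q$-exceptional. It is also effective and $q$-nef, and hence it is zero. Thus $M_k$ is numerically trivial over $X_i$, and $\Phi_k=0$. We conclude that $\Phi=0$, so $q^*D_i=P$ is nef.
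\end{proof}

\section{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{t-slope}]
We use the notation of Subsection \ref{ss-sketch}. The constants $C_0,C_1,\ldots$ depend only on the pair, on $W$ and on $\eta$. Let $e_1,\ldots,e_b$ be a basis of $H^2(W,\Z)$ modulo torsion. By Lelong's inequality, a sufficiently large K\"ahler class $\omega_W$ on $W$ satisfies
\[\omega_W\cdot\Gamma\geq\mult_w\Gamma\qquad\text{and}\qquad\omega_W\cdot\Gamma\geq|e_k\cdot\Gamma|\]
for all curves $\Gamma\subset W$, all $w\in W$ and all $k$. Choose $C_0>0$ such that $C_0p^*\eta-\omega_W$ is big.

\smallskip\noindent{\bf Step 1.}
The class $C_0p^*\xi-\omega_W$ is big. By \cite{Dem92}, it contains a closed positive current with analytic singularities, say of type $\mathfrak a^c$. As $T\eta-\xi$ is pseudo-effective, the mass of this current, and hence each Lelong number $c\ord_w\mathfrak a$, is at most $C_1T$. We may assume that $Y$ resolves $\mathfrak a$. Let $J\geq0$ be $c$ times the divisor of $\mathfrak a$ on $Y$. Then $r^*(C_0p^*\xi-\omega_W)-[J]$ is nef. The inequality ${\rm lct}_w(\mathfrak a)\geq1/\ord_w\mathfrak a$ shows that $\ord_EJ\leq C_1TA_W(E)$ for all $E$.

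Put $G^{(i)}=J+C_0G_i(\xi)$. By \eqref{e-G},
\begin{equation}\label{e-dom}
-G^{(i)}\cdot\Gamma\geq r^*\omega_W\cdot\Gamma\qquad\text{for every $q_i$-contracted curve }\Gamma,
\end{equation}
so $G^{(i)}$ satisfies \eqref{e-sesh} for $V=X_i$. The hypothesis on the steps says that $t_j\leq T$ for all $j$. By \eqref{e-disc}, there is therefore a number $\tau=C_2T\geq1$ such that, for all $i$ and $E$,
\begin{equation}\label{e-tau}
A_W(E)\leq\tau A_i(E),\qquad\ord_EG^{(i)}\leq\tau A_i(E).
\end{equation}
In particular \eqref{e-tame} holds on every $X_i$.

\smallskip\noindent{\bf Step 2.}
For $1\leq j\leq l$, apply Lemma \ref{l-mld} to a point of $X_j$ lying over $f_{j-1}(\Exc f_{j-1})$. We get a prime divisor $E_j$ with
\[A_i(E_j)<A_j(E_j)\leq a_n\qquad\text{for all }i<j.\]
We may assume that a simple normal crossing divisor $\Sigma\subset Y$ contains the $E_j$, the support of $J$ and all exceptional loci. Choose a K\"ahler class $\kappa_i$ on each $X_i$. Since $W$ is smooth, we can write
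\[q_i^*\kappa_i=r^*\alpha_i+[\Xi_i],\]
where $\alpha_i\in H^2(W,\R)$ and $\Xi_i$ is $r$-exceptional. Note that $\Xi_i$ is exceptional over every $X_j$.

Fix $i<j$ and put $E=E_j$. Let $(\ell,m)$ and $(\ell',m')$ be given by Proposition \ref{p-index} for $E$, on $X_i$ and on $X_j$ respectively. Then
\[u_{ij}=mm'(\ell'-\ell)\circ r^*\]
is an integral linear form on $H^2(W,\R)$. By \eqref{e-dom}, the classes $\pm r^*e_k-[G^{(i)}]$ are non-negative on $q_i$-contracted curves. So Proposition \ref{p-index}(2) and \eqref{e-tau} give $|\ell(r^*e_k)|\leq\ord_EG^{(i)}\leq\tau a_n$. The same bound holds for $\ell'$. Hence
\begin{equation}\label{e-height}
|u_{ij}(e_k)|\leq C_3T^{2n+1}\qquad(1\leq k\leq b).
\end{equation}

\smallskip\noindent{\bf Step 3.}
We claim that
\begin{equation}\label{e-sep}
u_{ij}(\alpha_j)\leq0<u_{ij}(\alpha_i).
\end{equation}
The class $r^*\alpha_j+[\Xi_j]$ is nef, and it is trivial over $X_j$. So $\ell(r^*\alpha_j)\geq\ord_E\Xi_j=\ell'(r^*\alpha_j)$, which is the first inequality. For the second, choose $s>0$ such that $\kappa_i+sD_i$ is K\"ahler. The nef class $q_i^*(\kappa_i+sD_i)$ has the same degree on $q_j$-contracted curves as $r^*\alpha_i+[\Xi_i+s(N_j-N_i)]$, and the divisor in brackets is $q_j$-exceptional. Therefore
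\[\ell'(r^*\alpha_i)\geq\ord_E\Xi_i+s(A_j(E)-A_i(E))>\ord_E\Xi_i=\ell(r^*\alpha_i).\]

Let $\mathcal U$ be the set of all integral linear forms satisfying the bound \eqref{e-height}. Then $|\mathcal U|\leq C_4T^{(2n+1)b}$. By \eqref{e-sep}, the subsets $\{u\in\mathcal U:u(\alpha_i)>0\}$, for $0\leq i\leq l$, are pairwise distinct. Open half-spaces through the origin of $\R^b$ cut out at most $(|\mathcal U|+1)^b$ subsets of $\mathcal U$, for instance by the Sauer--Shelah lemma. Thus $l\leq C_5T^{(2n+1)b^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Rescaling $\omega$ does not change the program, so we may assume that $\|\omega\|=1$. Put $v=\int_F\omega^k$, which is bounded above independently of $\omega$. Fix a K\"ahler class $\eta$. If $D$ is pseudo-effective, let $\theta=D$, and let $P$ be the semiample class from the proof of Proposition \ref{p-gap}, regarded on a fixed common projective resolution $\mu:W'\to X$ of $X$ and $X_{\min}$. Otherwise let $\theta=0$, $P=0$ and $\mu=p$. In both cases $\mu^*\theta-P$ is pseudo-effective, and
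\[(P+\mu^*\omega)^n\geq P^{n-k}\cdot(\mu^*\omega)^k=c_1v\]
for a constant $c_1>0$.

By \cite{Pop16}, if $\alpha$ and $\alpha'$ are nef classes on a compact K\"ahler manifold and $\alpha^n>n\alpha^{n-1}\cdot\alpha'$, then $\alpha-\alpha'$ is big. The number $(P+\mu^*\omega)^{n-1}\cdot\mu^*\eta$ is bounded independently of $\omega$. So there is a constant $c_2>0$ such that $\theta+\omega-c_2v\eta$ is pseudo-effective. Set
\[\xi=\frac{\theta+\omega}{c_2v},\qquad T=\frac{c_3}{v},\]
where $c_3$ is a sufficiently large constant. Then $T\geq1$, and $\xi-\eta$ and $T\eta-\xi$ are pseudo-effective. Moreover $\theta_i\cdot R_i\leq0$, and Proposition \ref{p-gap} gives $\omega_i\cdot R_i\leq-\delta^{-1}D_i\cdot R_i$. So $(TD_i+\xi_i)\cdot R_i\leq0$ for every step, provided that $c_3\geq1/(c_2\delta)$. We conclude by Theorem \ref{t-slope}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-rat}]
We take $W=X$. Then \eqref{e-disc} holds with $\epsilon=1/d$. Let $t=1/\lambda_i$ and $j\in\{i,i+1\}$. The scaling numbers are non-increasing, so $\ord_EG_j(\omega)\leq tA_j(E)$ for all $E$.

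In case (b), the divisor $G=G_j(\omega)$ satisfies \eqref{e-sesh} for $V=X_j$. In case (a), by \cite{Dem96} there is an integer $h$, depending only on $n$, such that $H'=h(K_X+(n+2)H)$ is very ample. We put
\[G=h\bigl(K_{Y/X}-K_{Y/X_j}+(n+2)G_j(\omega)\bigr).\]
This divisor is $q_j$-exceptional, and $-G\cdot\Gamma=H'\cdot r_*\Gamma$ for every $q_j$-contracted curve $\Gamma$. So \eqref{e-sesh} holds again. Also $\ord_EG\leq h(A_X(E)+(n+2)tA_j(E))$. In both cases we get \eqref{e-tame} with $\tau=C'(1+t)$, where $C'$ depends only on $n$ and $d$.

By Lemma \ref{l-mld}, there is a prime divisor $E$ with $A_i(E)<A_{i+1}(E)\leq a_n$. Put $e=\ord_E\Delta_i\in(0,a_n]$. Let $(\ell,m)$ and $(\ell',m')$ be given by Proposition \ref{p-index} for $E$, on $X_i$ and on $X_{i+1}$ respectively. Let $\alpha$ be an integral class with $(1,1)$-part $\omega$. It has the same degree as $\omega$ on every curve. So \eqref{e-G} and the last assertion of Proposition \ref{p-index} give
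\[(\ell'-\ell)(r^*\alpha)=te,\qquad(\ell'-\ell)(r^*(dD))=-de.\]
Both $mm'te$ and $mm'de$ are therefore integers. Thus $t$ is rational, with denominator at most
\[mm'de\leq da_n\bigl((n+1)(n+2)C'(1+t)\bigr)^{2n}.\]
The last assertion follows because $(0,T]$ contains at most $TQ^2$ fractions with denominator at most $Q$, and a final Mori fibre space contributes at most one more scaling number.
\end{proof}

\end{document}
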